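\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\NP}{\ensuremath{\mathsf{NP}}}
\newcommand{\fit}{\ensuremath{\ell_\infty}\textsf{-Tree-Fitting}}
\newcommand{\opt}{\mathsf{OPT}}
\newcommand{\norm}[1]{\lVert #1\rVert_\infty}

\title{\bf Tight Inapproximability of Fitting Tree Metrics\\ in the Maximum Norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The input to the \fit{} problem is a matrix of distances between $n$ points. The task is to find a tree metric whose largest deviation from the matrix is as small as possible.

Agarwala et al.\ [SODA'96, SICOMP'99] gave a $3$-approximation algorithm and proved that a factor below $9/8$ is \NP-hard to achieve. They left the gap between these bounds open.

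We show that the threshold for \NP-hardness is $3/2$. For every $\varepsilon>0$, approximation within $3/2-\varepsilon$ is \NP-hard, while approximation within $3/2+\varepsilon$ is possible in quasi-polynomial time. We also give a $2$-approximation algorithm that runs in polynomial time.

The hardness proof adapts the \emph{cloud systems} that Fleischmann, Karlov, Karthik C.\,S., Padaki, and Zharkov introduced for diameter clustering. The matching algorithm uses the minimax theorem to show that an optimal tree has a root whose distances to all input points can be estimated from $O(\log n)$ rows of the matrix.
\end{abstract}

\section{Introduction}\label{sec:intro}

Fitting a tree to measured distances is a basic task of numerical taxonomy, and it goes back at least to Cavalli-Sforza and Edwards \cite{CE}. In the \fit{} problem we receive a distance matrix $D$ on a set $X$. We must place $X$ in an edge-weighted tree, which may have additional vertices, so that the induced metric $T$ minimizes
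\[\norm{D-T}=\max_{x,y\in X}|D(x,y)-T(x,y)|.\]
Section~\ref{sec:prelim} gives the formal definitions.

Farach, Kannan, and Warnow \cite{FKW} solved the problem in polynomial time when the tree must be an ultrametric, that is, when all points must be equally far from a root. For general trees, Agarwala, Bafna, Farach, Paterson, and Thorup \cite{ABFPT} obtained a $3$-approximation by a reduction to the ultrametric case. They also proved that a factor below $9/8$ is \NP-hard to achieve. Chepoi and Fichet \cite{CF} later gave a simpler derivation of the factor $3$.

Subsequent work studied other measures of error \cite{AC}, and obtained constant factors for the total error \cite{CDKPT} and for the number of disagreements \cite{Kip}. For the maximum error, the best bounds known to us are still $9/8$ and $3$.

\begin{center}\emph{Up to what factor is \fit{} \NP-hard to approximate?}\end{center}

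\subsection{Our Results}

We answer this question, assuming that \NP{} does not have quasi-polynomial time algorithms. We begin with the lower bound.

\begin{theorem}[formalized in Theorem~\ref{thm:hard}]\label{thm:i1}
For every $\varepsilon>0$, it is \NP-hard to approximate \fit{} within a factor of $3/2-\varepsilon$. This holds even if $D$ is a metric with only three nonzero values.
\end{theorem}

The constant $3/2$ is matched by an algorithm. Let $n=|X|$, and let $L$ be the bit length of the input.

\begin{theorem}[formalized in Theorem~\ref{thm:qp}]\label{thm:i2}
For every $\varepsilon>0$, \fit{} has a deterministic $(3/2+\varepsilon)$-approximation algorithm with running time $n^{O(\varepsilon^{-2}\log n)}L^{O(1)}$.
\end{theorem}

Hence Theorem~\ref{thm:i1} holds for no larger constant, unless $\NP\subseteq\mathsf{DTIME}(n^{O(\log n)})$. One ingredient of the algorithm also improves the factor $3$ in polynomial time.

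\begin{theorem}[formalized in Theorem~\ref{thm:two}]
\fit{} has a deterministic polynomial time $2$-approximation algorithm.
\end{theorem}

We do not reach $3/2+\varepsilon$ in polynomial time. Table~\ref{tab} compares the bounds.

\begin{table}[h]
\centering\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|c|}\hline
 & \NP-hardness & Quasi-polynomial time & Polynomial time\\\hline
\cite{ABFPT} & $9/8-\varepsilon$ & $3$ & $3$\\\hline
This paper & $\mathbf{3/2-\varepsilon}$ & $\mathbf{3/2+\varepsilon}$ & $\mathbf{2}$\\\hline
\end{tabular}
\caption{Approximation factors for \fit.}\label{tab}
\end{table}

\subsection{Our Techniques}

\paragraph{Clouds.} Fleischmann, Karlov, Karthik C.\,S., Padaki, and Zharkov \cite{FKKPZ} reduce hypergraph coloring to diameter clustering by representing each vertex with a \emph{cloud} of points instead of a single point. Their Euclidean clouds are fine nets of continuous regions, so the instance contains many intermediate distances. A proximity condition turns a coloring into a good clustering, and a spread condition recovers a coloring from a good clustering. We follow this plan, with one change. Our nets do not lie in a fixed space. They lie in the tree that is being fitted, and their placement encodes the coloring.

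\paragraph{A cloud that crosses a star.} Consider a star with legs of length $1$, and put a point called a \emph{hub} at the end of each leg. A vertex $v$ is represented by a chain of points that must travel in tiny steps from one hub to another. The chain consists of three clouds, one for each color. In the intended solution, the cloud of the color of $v$ is a fine net of the whole route, and the other two clouds wait at the hubs. If two adjacent vertices use different legs, their clouds of the same color are at distance at least $1$, because one of the two is waiting. We can therefore ask for these clouds to be far apart.

\paragraph{Making the chains meet.} An arbitrary solution need not resemble a star. However, the hubs can always be paired so that the routes between partners pass through a common vertex, namely a centroid. We include a copy of each chain for every pair of hubs. Whatever the pairing is, each vertex then has a chain through the centroid. A cloud that comes close to the centroid determines the color of that vertex.

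\paragraph{From heights to a tree.} For the algorithms, suppose that some tree has error $\eta$. Call the distance from a root to a point its \emph{height}, and suppose that each height is known to lie in an interval of length $w$. Fixing the heights at the midpoints, as in \cite{ABFPT}, leads to error $\eta+w$. We instead start at the lower endpoints and raise a height only when every feasible tree requires it. This gives error $\eta+w/2$. Taking an input point as the root gives $w=2\eta$, and hence the factor $2$.

\paragraph{A better root.} To reach $3/2$ we need $w\approx\eta$. We estimate heights by averaging rows of a truncated version of $D$. The minimax theorem shows that the uncertainties on the two sides of any edge sum to at most $2\eta$. It follows that at some point of the tree every side has uncertainty at most $\eta$. The sampling argument of Alth\"ofer \cite{Alt} and of Lipton and Young \cite{LY} reduces each average to $O(\log n)$ rows, which we enumerate.

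\subsection{Open Problems}

\begin{itemize}
\item What is the best factor in polynomial time? Unless $\mathsf{P}=\NP$, it lies in $[3/2,2]$. By Theorem~\ref{thm:i2}, a lower bound above $3/2$ should not be expected to come from \NP-hardness, but it might follow from the Exponential Time Hypothesis.
\item Can cloud systems give strong hardness results for fitting trees under the total error?
\end{itemize}

\subsection{Organization of the Paper}

Section~\ref{sec:prelim} collects definitions and standard facts. Section~\ref{sec:cloud} defines cloud systems for trees and gives the reduction. Section~\ref{sec:hard} constructs such systems. Section~\ref{sec:barrier} presents the two algorithms, which form a barrier to stronger hardness.

\section{Preliminaries}\label{sec:prelim}

\subsection{Tree Fitting Objective}

\begin{definition}[\fit]
A \emph{distance matrix} on a set $X$ of $n\ge3$ points is a symmetric map $D:X\times X\to\mathbb{Q}_{\ge0}$ with zero diagonal. A \emph{tree metric} on $X$ is obtained by mapping $X$ to the vertices of a finite tree with nonnegative edge lengths and taking path lengths. Given $D$, the \fit{} problem asks for a tree metric $T$ that minimizes $\norm{D-T}$. We denote the minimum by $\opt(D)$.
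\end{definition}

\begin{remark}\label{rem:normal}
Edges of length zero are allowed, so every tree metric has a realization whose leaves are exactly the points of $X$ and whose other vertices have degree $3$. We use such a realization whenever we analyze a tree metric. Once its shape is fixed, the best edge lengths solve a linear program with $2n-2$ nonnegative variables and coefficients in $\{0,\pm1\}$. Thus the minimum is attained. If $D$ is integral, Cramer's rule shows that $\opt(D)$ is a fraction with denominator at most $(2n)!$.
\end{remark}

\subsection{Roots and Heights}

For a vertex $u$ of a tree, let $h_u(x)$ be the distance from $u$ to $x\in X$. A \emph{root} $o$ is a point of an edge $uv$, specified by a parameter $\theta\in[0,1]$. Its \emph{height function} is $h_o=(1-\theta)h_u+\theta h_v$. The quantity
\[g_o(x,y)=h_o(x)+h_o(y)-T(x,y)\]
is twice the length shared by the paths from $o$ to $x$ and to $y$. It is nonnegative, it vanishes if $o$ is on the path from $x$ to $y$, and it satisfies
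\begin{equation}\label{eq:ultra}
g_o(x,z)\ge\min\{g_o(x,y),g_o(y,z)\}.
\end{equation}
We also need the standard converse.

\begin{lemma}\label{lem:glue}
Let $h:X\to\mathbb{R}_{\ge0}$.  Let $g$ be a symmetric function on pairs of distinct points that satisfies \eqref{eq:ultra} on distinct triples, with $0\le g(x,y)\le2\min\{h(x),h(y)\}$. Then $T(x,y)=h(x)+h(y)-g(x,y)$, for $x\ne y$, defines a tree metric.
\end{lemma}
\begin{proof}
Take a segment $[0,h(x)]$ for each $x$, and glue the segments of $x$ and $y$ along $[0,g(x,y)/2]$. At each level the gluing is an equivalence relation by \eqref{eq:ultra}, and these relations become finer as the level increases. The result is a tree rooted at level $0$. Place $x$ at the end of its segment.
\end{proof}

\subsection{Coloring}

Two distinct vertices of a $3$-uniform hypergraph $\mathcal H=(V,E)$ are \emph{adjacent} if some hyperedge contains both. A map $V\to\{1,2,3\}$ is a \emph{panchromatic coloring} if adjacent vertices receive different colors.

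\begin{remark}\label{rem:col}
Deciding whether such a coloring exists is \NP-hard. As noted in \cite{FKKPZ}, the problem includes $3$-edge-coloring of cubic graphs, which Holyer \cite{Hol} proved \NP-hard.
\end{remark}

\section{Cloud Systems for Trees}\label{sec:cloud}

The following definition is modeled on the one in \cite{FKKPZ}. Our spread condition concerns the whole point set instead of one hyperedge at a time.

\begin{definition}[$\delta$-cloud system]
Let $0<\delta\le1$. A \emph{$\delta$-cloud system} of a $3$-uniform hypergraph $\mathcal H$ is a finite set $X$ with two disjoint families of unordered pairs of distinct points, called \emph{near} and \emph{far} pairs, such that the following hold.
\begin{itemize}
\item \textbf{(Proximity)} If $\mathcal H$ has a panchromatic coloring, then $X$ can be mapped into a tree of diameter at most $2$ so that near pairs are at distance at most $\delta$ and far pairs are at distance at least $1$.
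\item \textbf{(Spread)} If there are a tree metric $T$ on $X$ and a number $\beta$ with $T\le\beta$ on all near pairs and $T>\beta$ on all far pairs, then $\mathcal H$ has a panchromatic coloring.
\end{itemize}
\end{definition}

\begin{theorem}\label{thm:red}
Given a $\delta$-cloud system of $\mathcal H$, define for distinct $x,y\in X$
\[D(x,y)=\begin{cases}3+\delta&\text{if $\{x,y\}$ is near,}\\ 6&\text{if $\{x,y\}$ is far,}\\ 5&\text{otherwise.}\end{cases}\]
Then $D$ is a metric with the following properties.
\begin{itemize}
\item \textbf{\textup{Completeness:}} If $\mathcal H$ has a panchromatic coloring, then $\opt(D)\le1$.
\item \textbf{\textup{Soundness:}} Otherwise, $\opt(D)\ge(3-\delta)/2$.
\end{itemize}
\end{theorem}
\begin{proof}
All nonzero values of $D$ lie in $[3,6]$, so the triangle inequality holds.

For completeness, take the tree from the proximity condition. Attach each $x\in X$ to its image by a new edge of length $2$. The resulting tree metric takes values in $[4,4+\delta]$ on near pairs, in $[5,6]$ on far pairs, and in $[4,6]$ on all other pairs. In each case it differs from $D$ by at most $1$.

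For soundness, suppose that $\norm{D-T}<(3-\delta)/2$, and put $\beta=(9+\delta)/2$. On near pairs, $T<3+\delta+(3-\delta)/2=\beta$. On far pairs, $T>6-(3-\delta)/2=\beta$. The spread condition now gives a panchromatic coloring.
\end{proof}

\section{Hardness of Approximation}\label{sec:hard}

We construct cloud systems with $\delta$ arbitrarily small.

\begin{definition}\label{def:con}
Let $\mathcal H=(V,E)$ be a $3$-uniform hypergraph, and let $k\ge2$ be an integer. Let $Z$ be an ordered set of $2|V|+2$ points, called \emph{hubs}. For all hubs $s<t$, each $v\in V$, and each $c\in\{1,2,3\}$, create a \emph{cloud} $P^{st}_{v,c}$, which is a sequence of $k+1$ new points. The set $X$ consists of the hubs and the points of all clouds. The \emph{chain} $C^{st}_v$ is the concatenated sequence
\[s,\quad P^{st}_{v,1},\quad P^{st}_{v,2},\quad P^{st}_{v,3},\quad t.\]
Two points are near if they are consecutive in a chain. Two points are far in either of the following cases.
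\begin{enumerate}
\item They are distinct hubs.
\item One lies in $P^{st}_{v,c}$ and the other in $P^{s't'}_{v',c}$, for the same color $c$, where $v$ and $v'$ are adjacent and $\{s,t\}\cap\{s',t'\}=\emptyset$.
\end{enumerate}
\end{definition}

No pair is both near and far, and $|X|=O(k|V|^3)$.

\begin{lemma}\label{lem:cloud}
Definition~\ref{def:con} gives a $(2/k)$-cloud system of $\mathcal H$.
\end{lemma}
\begin{proof}
We first verify proximity. Let $\chi$ be a panchromatic coloring. Take a star with one leg of length $1$ for each hub, and map each hub to the end of its leg. Map the cloud $P^{st}_{v,c}$ as follows.
\begin{itemize}
\item If $c<\chi(v)$, put all of its points at $s$.
\item If $c>\chi(v)$, put all of its points at $t$.
\item If $c=\chi(v)$, space its points evenly and in order along the path from $s$ to $t$, with the first at $s$ and the last at $t$.
\end{itemize}
The star has diameter $2$. Consecutive points of a chain are at distance at most $2/k$, and distinct hubs are at distance $2$. It remains to consider a far pair $x\in P^{st}_{v,c}$, $y\in P^{s't'}_{v',c}$. Since $v$ and $v'$ are adjacent, we may assume by symmetry that $\chi(v)\ne c$. Then $x$ is at the end of the leg of $s$ or of $t$. The point $y$ is on the leg of $s'$ or of $t'$, which is a different leg. Their distance is therefore at least $1$.

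We now verify spread. Let $T$ and $\beta$ be as in that condition, and realize $T$ as in Remark~\ref{rem:normal}. Choose a centroid $o$ for the hubs, that is, a vertex whose removal leaves at most $|Z|/2$ hubs in each component. Since $|Z|\ge4$, this vertex is not a leaf. List the hubs component by component, and match the $i$th hub with the $(i+|Z|/2)$th for $1\le i\le|Z|/2$. This gives $|V|+1$ disjoint pairs. The two hubs of a pair lie in different components, so the path between them contains $o$.

Call $x\in X$ \emph{central} if $h_o(x)\le\beta/2$. Two central points are at distance at most $\beta$, so they cannot form a far pair. In particular, at most one hub is central. We can thus assign to each $v\in V$ its own matched pair $s_v<t_v$ of noncentral hubs.

Fix $v$. Joining consecutive points of $C_v^{s_vt_v}$ by their tree paths gives a walk from $s_v$ to $t_v$, and this walk must visit $o$. Hence some near pair $x,y$ of the chain satisfies
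\[h_o(x)+h_o(y)=T(x,y)\le\beta.\]
One of $x,y$ is central. Call it $x_v$. It is neither $s_v$ nor $t_v$, so it belongs to a cloud $P_{v,c}^{s_vt_v}$. Set $\chi(v)=c$.

If adjacent vertices $v,v'$ received the same color, then the central points $x_v,x_{v'}$ would form a far pair, because their pairs of hubs are disjoint. This is impossible, so $\chi$ is panchromatic.
\end{proof}

\begin{theorem}[hardness of \fit]\label{thm:hard}
Fix an integer $k\ge2$. Given a metric $D$ whose nonzero values lie in $\{3+2/k,\,5,\,6\}$, distinguishing the following cases is \NP-hard.
\begin{itemize}
\item \textbf{\textup{Completeness:}} $\opt(D)\le1$.
\item \textbf{\textup{Soundness:}} $\opt(D)\ge3/2-1/k$.
\end{itemize}
\end{theorem}
\begin{proof}
The system in Definition~\ref{def:con} can be built in polynomial time. Combine Lemma~\ref{lem:cloud}, Theorem~\ref{thm:red}, and Remark~\ref{rem:col}.
\end{proof}

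\section{Barriers to Stronger Hardness}\label{sec:barrier}

In the tree built for completeness, the error is $1$ and all heights from the center of the star lie in $[2,3]$. So the heights are known in advance up to an interval whose length equals the error. We show that such information always suffices for a $3/2$-approximation, and then that almost as much information can be guessed for every instance.

\subsection{From Approximate Heights to a Tree}

\begin{lemma}\label{lem:complete}
There is a polynomial time algorithm that takes $D$, rationals $\eta,w\ge0$, and a function $U:X\to\mathbb{Q}$, and either fails or returns a tree metric $T$ with
\[\norm{D-T}\le\eta+w/2.\]
It does not fail if some tree metric $T^*$ with $\norm{D-T^*}\le\eta$ has a root $o$ with $U-w\le h_o\le U$.
\end{lemma}
\begin{proof}
Scale the input so that $D,\eta,w,U$ are integral, and put $\ell=U-w$. Let $d$ be the shortest path distance in the complete graph on $X$ with edge lengths $D(x,y)+\eta$. For a function $h$ on $X$ and distinct $x,y$, define
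\[\lambda_h(x,y)=\max\{0,\ h(x)+h(y)-D(x,y)-\eta\},\qquad
\Lambda_h(x,y)=\max_{Q}\ \min_{ij\in Q}\lambda_h(i,j).\]
Here $Q$ ranges over the simple paths from $x$ to $y$ in the complete graph. This is the bottleneck closure used in ultrametric fitting \cite{FKW,CF}, and it can be computed from a maximum spanning tree. The algorithm is as follows.
\begin{enumerate}
\item Set $h(x)=\max\{0,\ell(x)\}$ for all $x$.
\item Simultaneously replace every $h(x)$ by $\max_{y\in X}(h(y)-d(x,y))$. If now $h(x)>U(x)$ for some $x$, fail.
\item Look for distinct $x,y$ with
\begin{equation}\label{eq:viol}
h(x)+h(y)-\Lambda_h(x,y)<D(x,y)-\eta-w.
\end{equation}
If such a pair exists, put
\[t=\Lambda_h(x,y)+D(x,y)-\eta-w-\ell(x)-\ell(y),\]
set $h(x)=\ell(x)+t$ and $h(y)=\ell(y)+t$, and return to step 2.
\item Otherwise, output $T(x,y)=h(x)+h(y)-\Lambda_h(x,y)+w/2$ for $x\ne y$.
\end{enumerate}

\emph{Running time.} Call $h(x)-\ell(x)$ the excess of $x$. Excesses start as nonnegative integers, and step 2 does not decrease them. Inequality \eqref{eq:viol} says that the integer $t$ is greater than the sum of the excesses of $x$ and $y$. Step 3 therefore increases both, and it changes the smaller one from $a$ to at least $2a+1$. All excesses are at most $w$ whenever step 3 begins. So there are $O(n\log(w+2))$ iterations.

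\emph{The output.} After step 2 we have $h(z)-D(x,z)-\eta\le h(x)$ for all $x,z$. Since also $h\ge0$, this gives $\lambda_h(x,z)\le2h(x)$. Considering the first and last edges of a path, we obtain $0\le\Lambda_h(x,y)\le2\min\{h(x),h(y)\}$. Concatenating paths shows that $\Lambda_h$ satisfies \eqref{eq:ultra}. By Lemma~\ref{lem:glue},
\[T_0(x,y)=h(x)+h(y)-\Lambda_h(x,y)\]
is a tree metric. Since $\Lambda_h\ge\lambda_h$ and no pair satisfies \eqref{eq:viol},
\[D(x,y)-\eta-w\le T_0(x,y)\le D(x,y)+\eta.\]
Moving each point to the end of a new pendant edge of length $w/4$ realizes $T$, and $\norm{D-T}\le\eta+w/2$.

\emph{No failure.} Suppose that $T^*$ and $o$ exist. We show that $h\le h_o$ throughout, which rules out failure because $h_o\le U$. The inequality holds after step 1. Step 2 preserves it, since $T^*\le d$ and $h_o(x)\ge h_o(y)-T^*(x,y)$.

Consider step 3. From $h\le h_o$, $T^*\le D+\eta$, and $g_o\ge0$ we get $\lambda_h\le g_o$. Applying \eqref{eq:ultra} along a path then gives $\Lambda_h\le g_o$. Consequently,
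\begin{align*}
h_o(x)&=g_o(x,y)+T^*(x,y)-h_o(y)\\
&\ge\Lambda_h(x,y)+D(x,y)-\eta-U(y)=\ell(x)+t.
\end{align*}
Symmetrically, $h_o(y)\ge\ell(y)+t$. So step 3 preserves the inequality as well.
\end{proof}

\begin{theorem}\label{thm:two}
A tree metric $T$ with $\norm{D-T}\le2\,\opt(D)$ can be computed in deterministic polynomial time.
\end{theorem}
\begin{proof}
Scale $D$ to be integral and fix $p\in X$. To \emph{test} a value $\eta$, run Lemma~\ref{lem:complete} with $U(x)=D(p,x)+\eta$ and $w=2\eta$. A successful test returns a tree of error at most $2\eta$. Every $\eta\ge\opt(D)$ succeeds, because we may root an optimal tree at $p$.

If $\eta=0$ succeeds, we are done. Otherwise, put $N=(2n)!$. By bisection of $[0,\norm{D}]$, find a failing value $\eta_0$ and a successful value $\eta_1$ with $0<\eta_1-\eta_0<N^{-2}$. Then $\opt(D)>\eta_0$. The interval $(\eta_0,\eta_1)$ contains at most one fraction with denominator at most $N$. If there is one, find it by continued fractions and test it too. Return the best tree found.

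By Remark~\ref{rem:normal}, either $\eta_1\le\opt(D)$ or we have tested $\opt(D)$ itself. In both cases the returned tree has error at most $2\,\opt(D)$.
\end{proof}

\subsection{A Root with Predictable Heights}\label{sec:root}

Fix $\eta>0$ and a tree metric $T^*$ with $\norm{D-T^*}\le\eta$, realized as in Remark~\ref{rem:normal}. We begin with crude estimates of its height functions.

\begin{definition}\label{def:crude}
For $p,q,r\in X$, not necessarily distinct, put
\[f_{pqr}(x)=D(x,p)-\tfrac12\bigl(D(p,q)+D(p,r)-D(q,r)\bigr).\]
Let $\mathcal B$ be the family of the at most $n^3$ functions $\max\{f_{pqr},f_{qrp},f_{rpq}\}-\tfrac52\eta$.
\end{definition}

\begin{lemma}\label{lem:crude}
For each vertex $u$ of the tree, some $b_u\in\mathcal B$ satisfies $0\le h_u-b_u\le5\eta$.
\end{lemma}
\begin{proof}
If $u$ is a leaf, take $p=q=r=u$. Otherwise, take one leaf from each of the three branches at $u$. Replacing $D$ by $T^*$ changes $f_{pqr}(x)$ by at most $\tfrac52\eta$, and turns it into
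\[T^*(x,p)-h_u(p)=h_u(x)-g_u(x,p).\]
The same holds for the other two functions, with $q$ and $r$ in place of $p$. The numbers $g_u(x,p)$, $g_u(x,q)$, $g_u(x,r)$ are nonnegative, and at least one is zero. So the maximum of the three functions is within $\tfrac52\eta$ of $h_u(x)$.
\end{proof}

Fix one such $b_u$ for each vertex. For the root $o$ with parameter $\theta$ on the edge $uv$, set
\[b_o=(1-\theta)b_u+\theta b_v,\qquad e_o=h_o-b_o=(1-\theta)e_u+\theta e_v.\]
Then $0\le e_o\le5\eta$. We keep the parameter $\theta$ even when the edge has length zero. Define two symmetric matrices on $X\times X$, including the diagonal, by
\begin{align}
M_o(x,y)&=\max\{D(x,y)-b_o(x)-b_o(y),\ -\eta\},\label{eq:M}\\
\sigma_o(x,y)&=M_o(x,y)-e_o(x)-e_o(y)\label{eq:sigma}\\
&=\max\{D(x,y)-T^*(x,y)-g_o(x,y),\ -\eta-e_o(x)-e_o(y)\}.\notag
\end{align}
The algorithm will guess $b_o$ and use the rows of $M_o$ to estimate the unknown correction $e_o$. The last expression shows that
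\begin{equation}\label{eq:bounds}
-11\eta\le\sigma_o\le\eta,\qquad -\eta\le M_o\le11\eta,
\end{equation}
and that
\begin{equation}\label{eq:sep}
\sigma_o(x,y)\ge-\eta\quad\text{whenever $o$ is on the path from $x$ to $y$.}
\end{equation}
We extend functions and matrices to probability distributions on $X$ by taking expectations, independently in each argument.

\begin{definition}[width]
The \emph{width} of a nonempty set $A\subseteq X$ at $o$ is
\[W_o(A)=\min_{\mu}\Bigl(\max_{x\in X}\sigma_o(x,\mu)-\min_{x\in A}\sigma_o(x,\mu)\Bigr),\]
where $\mu$ ranges over the probability distributions on $X$.
\end{definition}

The maximum is taken over all of $X$. This will let us combine the estimates for several sets $A$ without knowing which set contains a given point.

\begin{lemma}\label{lem:minimax}
Let $o$ be a point of an edge, possibly an endpoint, and let $A,B$ be the sets of leaves on the two sides of that edge. Then $W_o(A)+W_o(B)\le2\eta$.
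\end{lemma}
\begin{proof}
Consider the zero-sum game in which the minimizer chooses $y\in X$, the maximizer chooses $(x',x)\in X\times A$, and the payoff is $\sigma_o(x',y)-\sigma_o(x,y)$. Its value is $W_o(A)$. By the minimax theorem, the marginals of an optimal strategy of the maximizer are distributions $\nu'$ on $X$ and $\nu$ on $A$ with
\[W_o(A)\le\sigma_o(\nu',\mu)-\sigma_o(\nu,\mu)\quad\text{for every distribution $\mu$ on $X$.}\]
Likewise, there are distributions $\omega'$ on $X$ and $\omega$ on $B$ with
\[W_o(B)\le\sigma_o(\omega',\mu)-\sigma_o(\omega,\mu)\quad\text{for every distribution $\mu$ on $X$.}\]
Take $\mu=\omega'$ in the first inequality and $\mu=\nu$ in the second, and add them. Since $\sigma_o$ is symmetric, two terms cancel and leave
\[W_o(A)+W_o(B)\le\sigma_o(\nu',\omega')-\sigma_o(\omega,\nu).\]
By \eqref{eq:bounds}, $\sigma_o(\nu',\omega')\le\eta$. By \eqref{eq:sep}, $\sigma_o(\omega,\nu)\ge-\eta$.
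\end{proof}

\begin{lemma}\label{lem:root}
There are a root $o$ and nonempty sets $A_1,A_2,A_3$, not necessarily distinct, such that $A_1\cup A_2\cup A_3=X$ and $W_o(A_i)\le\eta$ for each $i$.
\end{lemma}
\begin{proof}
For an edge $uv$, let $A_{u\to v}$ be the set of leaves on the side of $v$.

\textbf{Case I:} Some vertex $u$ has $W_u(A_{u\to v})\le\eta$ for all of its neighbors $v$. Take $o=u$. If $u$ is not a leaf, these three sets cover $X$. If $u$ is a leaf, use $X\setminus\{u\}$ and $\{u\}$. The first has width at most $\eta$ by assumption. For the second, let $\mu$ be the point mass at $u$. Since $\sigma_u(u,u)=0$ and $\sigma_u\le\eta$, we get $W_u(\{u\})\le\eta$.

\textbf{Case II:} Each vertex $u$ can select an edge $uv$ with $W_u(A_{u\to v})>\eta$. A tree has more vertices than edges, so some edge $uv$ is selected by both of its endpoints. Put $A=A_{v\to u}$ and $B=A_{u\to v}$. Then $W_u(B)>\eta$ and $W_v(A)>\eta$. Lemma~\ref{lem:minimax} gives $W_v(B)<\eta$.

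The matrix $\sigma_o$, and hence $W_o(B)$, is continuous in the parameter of $o$ on this edge. So some $o$ on the edge has $W_o(B)=\eta$. Applying Lemma~\ref{lem:minimax} again gives $W_o(A)\le\eta$, and the sets $A$ and $B$ cover $X$.
\end{proof}

\subsection{The Matching Algorithm}

\begin{lemma}\label{lem:list}
Let $\eta>0$, and let $1/\gamma$ be a positive integer. From $D,\eta,\gamma$ one can enumerate $n^{O(\gamma^{-2}\log n)}$ functions $U:X\to\mathbb{Q}$, each in time polynomial in the input length and $1/\gamma$, with the following property. If a tree metric $T^*$ satisfies $\norm{D-T^*}\le\eta$, then some listed $U$ and some root $o$ of $T^*$ satisfy
\[h_o\le U\le h_o+(1+25\gamma)\eta.\]
\end{lemma}
\begin{proof}
Let $G$ be the set of integer multiples of $\gamma\eta$ in $[-11\eta,11\eta]$, and put $m=\lceil72\gamma^{-2}\ln(4n)\rceil$. For $b,b'\in\mathcal B$, write $b^\theta=(1-\theta)b+\theta b'$, and define $M^\theta$ from $b^\theta$ by the formula \eqref{eq:M}. Let $\Theta(b,b')\subseteq[0,1]$ consist of the multiples of $\gamma$ and of all $\theta$ at which one of the nonconstant affine functions
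\[\theta\longmapsto D(x,y)-b^\theta(x)-b^\theta(y)\qquad(x,y\in X)\]
takes a value in $G$. This set has $O(n^2/\gamma)$ elements.

We enumerate all $b,b'\in\mathcal B$, all $\theta\in\Theta(b,b')$, all multisets $S_1,S_2,S_3$ of $m$ points each, and all $c_1,c_2,c_3\in G$. Regarding each $S_i$ as its empirical distribution, we list
\[U(x)=b^\theta(x)+\max_{i\in\{1,2,3\}}\bigl(M^\theta(x,S_i)-c_i\bigr).\]
The list has the stated size. We now exhibit a good choice of the parameters.

\emph{Choosing $b,b',\theta$.} Let $o^*$ and $A_1,A_2,A_3$ be given by Lemma~\ref{lem:root}. Take an edge $uv$ containing $o^*$, and put $b=b_u$ and $b'=b_v$. Round the parameter of $o^*$ down to an element $\theta$ of $\Theta(b,b')$, and let $o$ be the corresponding root. Thus $b^\theta=b_o$ and $M^\theta=M_o$.

The parameter moves by at most $\gamma$, so $\norm{e_o-e_{o^*}}\le5\gamma\eta$. Between the two parameters no entry of $M$ crosses a value of $G$. By \eqref{eq:bounds}, this implies $\norm{M_o-M_{o^*}}\le\gamma\eta$. Hence $\norm{\sigma_o-\sigma_{o^*}}\le11\gamma\eta$, and
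\[W_o(A_i)\le(1+22\gamma)\eta\qquad(i=1,2,3).\]

\emph{Choosing $S_i$.} Let $\mu_i$ attain $W_o(A_i)$, and draw $m$ independent samples from it to form $S_i$. The entries of $\sigma_o$ lie in an interval of length $12\eta$. By Hoeffding's inequality and a union bound, the probability that $|\sigma_o(x,S_i)-\sigma_o(x,\mu_i)|>\gamma\eta$ for some $x$ is at most $2n\exp(-m\gamma^2/72)\le1/2$. Fix a sample for which this does not happen, and put $a_i=\min_{x\in A_i}\sigma_o(x,S_i)$. Then
\begin{equation}\label{eq:sample}
\sigma_o(x,S_i)-a_i\ge0\ \text{ on }A_i,\qquad
\sigma_o(x,S_i)-a_i\le(1+24\gamma)\eta\ \text{ on }X.
\end{equation}

\emph{Choosing $c_i$.} The number $a_i+e_o(S_i)$ lies in $[-11\eta,6\eta]$. Round it down to $c_i\in G$. By \eqref{eq:sigma},
\[b_o(x)+M_o(x,S_i)-c_i-h_o(x)=\bigl(\sigma_o(x,S_i)-a_i\bigr)+\bigl(a_i+e_o(S_i)-c_i\bigr).\]
The last bracket lies in $[0,\gamma\eta]$. By \eqref{eq:sample}, the left side is at most $(1+25\gamma)\eta$ for every $x$, and it is nonnegative for $x\in A_i$. The sets $A_i$ cover $X$, so taking the maximum over $i$ proves the lemma.
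\end{proof}

\begin{theorem}\label{thm:qp}
For every $0<\varepsilon\le1$, a tree metric $T$ with $\norm{D-T}\le(3/2+\varepsilon)\opt(D)$ can be computed deterministically in time $n^{O(\varepsilon^{-2}\log n)}L^{O(1)}$, where $L$ is the bit length of $D$.
\end{theorem}
\begin{proof}
Put $\gamma=1/\lceil27/\varepsilon\rceil$. Compute the tree of Theorem~\ref{thm:two}, and let $\rho$ be its error. If $\rho=0$, return it. Otherwise $\opt(D)\le\rho\le2\,\opt(D)$, so one of the values $\eta=j\gamma\rho/2$ with $j\in\{1,\dots,2/\gamma\}$ satisfies
\[\opt(D)\le\eta\le(1+\gamma)\opt(D).\]
For each of these values, and for each $U$ listed by Lemma~\ref{lem:list}, run Lemma~\ref{lem:complete} with $w=(1+25\gamma)\eta$. Return the best tree found.

For the right $\eta$, Lemma~\ref{lem:list} supplies a function $U$ with $U-w\le h_o\le U$ for some root $o$ of an optimal tree. That run does not fail, and its error is at most
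\[\eta+\frac w2\le\Bigl(\frac32+\frac{25\gamma}2\Bigr)(1+\gamma)\opt(D)\le\Bigl(\frac32+27\gamma\Bigr)\opt(D)\le\Bigl(\frac32+\varepsilon\Bigr)\opt(D).\qedhere\]
\end{proof}

\begin{corollary}
Approximating \fit{} within any constant below $3/2$ is \NP-hard. It is not \NP-hard within any constant above $3/2$, unless $\NP\subseteq\mathsf{DTIME}(n^{O(\log n)})$.
\end{corollary}
\begin{proof}
The first statement follows from Theorem~\ref{thm:hard}. For the second, compose a hypothetical polynomial time reduction with the algorithm of Theorem~\ref{thm:qp}.
\end{proof}

\end{document}
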